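# Conservative complex Hénon maps have disconnected Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a polynomial automorphism of $\mathbb C^2$ with positive entropy and Jacobian of modulus one has a disconnected Julia set. This was known for uniformly hyperbolic maps, by work of Bedford and Smillie. In each degree, the Jacobians of maps with connected Julia set in fact stay a definite distance from the unit circle. It follows that the equilibrium measure always has dimension less than 2. Combined with recent theorems of Dujardin, the result also proves his conjecture on automorphisms with the same equilibrium measure. The proof follows loops that have small linking number with a Green current.

## 1. Introduction

Let $f$ be a polynomial automorphism of $\mathbb C^2$ of dynamical degree $d\ge2$, or equivalently of positive entropy. Its Jacobian $\operatorname{Jac}f$ is constant, and $f$ is *conservative* if $|\operatorname{Jac}f|=1$. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit. Put
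$$U^\pm=\mathbb C^2\setminus K^\pm,\qquad J^\pm=\partial K^\pm,\qquad K=K^+\cap K^-,\qquad J=J^+\cap J^-.$$
Let $\mu_f$ be the equilibrium measure, with Lyapunov exponents $\chi^-<0<\chi^+$.

### Previous results

Bedford and Smillie [BS6] developed the theory of connectivity of the Julia set $J$. Their work left open whether $J$ can be connected when $f$ is conservative.

- They proved that it cannot be if $f$ is also uniformly hyperbolic [BS7, Cor. A.3]. Dujardin [D1] gave another proof, and showed that the connectedness locus is closed.
- Cantat and Dujardin [CD] proved that the connectedness locus is compact when the degree and Jacobian of *each* Hénon factor are fixed. They also exhibit a family of Jacobian 1, whose factors have diverging Jacobians, for which connectivity was undecided.
- In October 2026, Dujardin [D2, §3] recorded the conservative case as unresolved. He proved that $\mu_f=\mu_g$ forces $f$ and $g$ to share an iterate, except possibly when both are conservative with connected Julia sets. He conjectured that this exception is unnecessary [D2, Conj. 3.2].

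### New results

**Theorem A.** *If $f$ is a conservative polynomial automorphism of $\mathbb C^2$ with positive entropy, then $J$ is disconnected.*

By [FM], $f$ is conjugate to a *normal form*
$$f=h_m\circ\dots\circ h_1,\qquad h_n(x,y)=(y,\;p_n(y)-a_nx).$$
Here $a_n\neq0$, and $p_n$ is monic of degree $d_n\ge 2$ and centered (its roots sum to zero). Then $d=d_1\cdots d_m$ and $\operatorname{Jac}f=a_1\cdots a_m$.

**Theorem B.**

1. *If $f$ is in normal form, $|\operatorname{Jac}f|\le1$ and $J$ is connected, then $|\operatorname{Jac}f|^2\le|a_n|\le|\operatorname{Jac}f|^{-1}$ for all $n$.*
2. *Fix $(d_1,\dots,d_m)$ and $\delta>0$. The normal forms with connected Julia set and $\delta\le|\operatorname{Jac}f|\le1$ form a compact set.*
3. *For each $d$ there is $\theta_d\in(0,1)$ such that $J$ is disconnected whenever $f$ has dynamical degree $d$ and $\theta_d<|\operatorname{Jac}f|<\theta_d^{-1}$.*

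Theorem A is sharp: every nonzero complex number off the unit circle is the Jacobian of a map with connected Julia set (Proposition 7).

**Corollary C.** *Let $f,g$ be polynomial automorphisms of $\mathbb C^2$ with positive entropy.*

1. *If $f$ is conservative, then $\chi^+>\log d$.*
2. *The Hausdorff dimension of $\mu_f$ is less than $2$.*
3. *If $\mu_f=\mu_g$, then $f^N=g^M$ for some nonzero integers $M,N$.*

Part 3 combines Theorem A with the theorems of the preprint [D2].

### Method

Our use of loops resembles an idea of Roeder [R], developed further by Hruska and Roeder [HR]. One measures loops in the fibres of an invariant fibration by their linking number with an invariant closed current. The dynamics then produces loops with arbitrarily small nonzero linking number.

We work with the leaves of the Hubbard–Oberste-Vorth foliation of $U^+$ [HO] and the backward Green current. Our loops separate the slices of $K^-$ into pieces. The new observation is that, when $J$ is connected, the level of the Green function at which the pieces merge is a superharmonic function of the leaf (§3).

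Letting the linking number tend to zero gives a sharp inequality at tangencies between the forward and backward foliations (§4). These tangencies form the critical locus studied in [BS5, LR]. For a conservative map the inequality must be an equality (§5), and a power series computation shows that equality is impossible (§6).

## 2. Preliminaries

### Coordinates

Let $f$ be in normal form, and extend $p_n,a_n,d_n$ to $n\in\mathbb Z$ with period $m$. Let $(x_0,x_1)$ be the coordinates of $\mathbb C^2$, and define polynomials $x_n$ by
$$x_{n+1}+a_nx_{n-1}=p_n(x_n).$$
Then $x_n\circ f=x_{n+m}$. Each pair $(x_n,x_{n+1})$ is a global coordinate system, in which $f$ is a cyclic permutation of the normal form. So **whatever we prove at index $0$ holds at every index.**

The Green functions $G^\pm=\lim d^{-k}\log^+\|f^{\pm k}\|$ are continuous and plurisubharmonic. They vanish exactly on $K^\pm$ and are pluriharmonic on $U^\pm$ [BS1, HO]. We use the normalization
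$$u=d_0\,G^-,\qquad u\circ f=u/d .$$
Put
$$\beta_n=-\sum_{j\ge0}\frac{\log|a_{n-j}|}{d_nd_{n-1}\cdots d_{n-j}} .$$
Then
$$\log|a_n|=\beta_{n-1}-d_n\beta_n,\qquad \sum_{n=1}^m(d_n-1)\beta_n=-\log|\operatorname{Jac}f|. \tag{1}$$

For large $R$, the Böttcher functions [HO] are defined on $V^\pm=\{|x_{\pm1}|>\max(|x_0|,R)\}$ by
$$\varphi^+=x_1\prod_{n\ge1}\Big(\frac{x_{n+1}}{x_n^{d_n}}\Big)^{1/(d_1\cdots d_n)},\qquad 
\varphi^-=x_{-1}\prod_{n\ge1}\Big(\frac{a_{-n}x_{-n-1}}{x_{-n}^{d_{-n}}}\Big)^{1/(d_{-1}\cdots d_{-n})}.$$
The ratios are close to 1, and we take principal roots. We have $f(V^+)\subset V^+$ and $\varphi^+\circ f=(\varphi^+)^d$. Telescoping gives
$$G^+=\log|\varphi^+|\ \text{ on }V^+,\qquad u=\log|\varphi^-|+\beta_{-1}\ \text{ on }V^-. \tag{2}$$
Since the $p_n$ are centered, every ratio in the product for $\varphi^\pm$ is $1+O((1+|x_0|)/|x_{\pm1}|^2)$, uniformly in $n$. Hence
$$\varphi^\pm=x_{\pm1}+O\big((1+|x_0|)/|x_{\pm1}|\big)\quad\text{on }V^\pm. \tag{3}$$

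### Results we quote

**(F1)** Suppose that $|\operatorname{Jac}f|\le1$ and $J$ is connected. For large $\sigma$, the set $J^-\cap\{G^+>\sigma\}$ lies in $V^+$. The function $\varphi^+$ extends continuously from this set to $J^-\cap U^+$, and still satisfies $\varphi^+\circ f=(\varphi^+)^d$. The set $J^-\cap U^+$ is laminated by Riemann surfaces, and $\varphi^+$ maps each leaf onto $\{|\zeta|>1\}$ as a holomorphic covering [BS6, Thms. 0.2 and 2.1, and §4].

**(F2)** Suppose that $|\operatorname{Jac}f|\le1$. Then $J$ is connected if and only if $G^+$ has no critical point on $W^u(p)\cap U^+$ for $\mu_f$-almost every $p$. This is also equivalent to $\chi^+=\log d$ [BS5; BS6, Thms. 0.2 and 7.3].

**(F3)** The set $J$ is connected if and only if $K$ is (see [BS6] and [D2, §3]). This is a closed condition on normal forms of a given multidegree [D1].

Of these three facts, Theorem A uses only (F1).

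### Linking numbers

Let $T=\frac1{2\pi}dd^cu$, where $d^c=i(\bar\partial-\partial)$. Following [R], the linking number with $T$ of a loop $\gamma\subset U^-$ is the pairing of $T$ with any 2-chain bounded by $\gamma$. Equivalently,
$$\operatorname{lk}(\gamma)=\frac1{2\pi}\int_\gamma d^cu .$$
We use three immediate properties.

- We have $\operatorname{lk}(f\gamma)=\operatorname{lk}(\gamma)/d$.
- For $\gamma\subset V^-$, $\operatorname{lk}(\gamma)$ is the winding number of $\varphi^-$ along $\gamma$.
- If $\operatorname{lk}(\gamma)\ne0$, every disc bounded by $\gamma$ meets $K^-$.

### An invariant family of discs

Let $|\zeta|$ be large and $|t|<\frac23|\zeta|$. By (3) and Rouché's theorem, exactly one point of $V^+$ has $x_0=t$ and $\varphi^+=\zeta$. This point depends holomorphically on $(t,\zeta)$ and has $x_1=\zeta+O(1)$. So for $\operatorname{Re}s$ large,
$$D(s)=\{\varphi^+=e^s,\ |x_0|\le|e^s|/2\}\subset V^+$$
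is a closed holomorphic disc with coordinate $x_0$.

Fix $\sigma>0$ so large that, on the half-plane $H=\{\operatorname{Re}s>\sigma\}$,
$$u>\operatorname{Re}s\ \text{ on }\partial D(s),\qquad f(D(s))\subset\operatorname{int}D(d\cdot s). \tag{4}$$
The first property holds because $|x_{-1}|\asymp|e^s|^{d_0}$ on $\partial D(s)$, so $u=d_0\operatorname{Re}s+O(1)$ there. The second holds because $|x_m|^{d_m}\asymp|x_{m+1}|\asymp|e^s|^d$ on $D(s)$. When (F1) applies, we also take $\sigma$ large enough for it.

The coordinate $z=x_0e^{-s}$ identifies $D(s)$ with $\mathbb D=\{|z|\le1/2\}$. In this way $u$ becomes a function $U(s,z)=U_s(z)$ on $H\times\mathbb D$.

**Lemma 1.** *Suppose that $|\operatorname{Jac}f|\le1$ and $J$ is connected. Then $\{U=0\}$ is the disjoint union of the graphs of a family $\mathcal G$ of holomorphic maps $H\to\operatorname{int}\mathbb D$. The family $\mathcal G$ is compact for locally uniform convergence.*

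*Proof.* For $t>0$, the map $f^{-1}$ sends the compact set $K^-\cap\{G^+\le t\}$ onto its subset $K^-\cap\{G^+\le t/d\}$, and does not decrease volume. Hence $K^-\cap U^+$ has zero volume, so it equals $J^-\cap U^+$.

Let $P\in D(s_0)\cap K^-$. By (F1), the exponential map lifts to a holomorphic map $\gamma$ from $H$ to the leaf through $P$, with $\gamma(s_0)=P$ and $\varphi^+(\gamma(s))=e^s$. Since $G^+(\gamma(s))=\operatorname{Re}s$, we have $\gamma(s)\in V^+$.

By (4), $g(s)=e^{-s}x_0(\gamma(s))$ never has modulus $1/2$. So $|g|<1/2$ and $\gamma(s)\in D(s)$ throughout $H$. By uniqueness of lifts, two such graphs are equal or disjoint.

The family is normal. If $g_n\in\mathcal G$ converge to $g$, the graph of $g$ lies in $\{U=0\}$, so it meets the graph of some $\tilde g\in\mathcal G$. Each $g_n-\tilde g$ vanishes identically or nowhere. Hurwitz's theorem gives $g=\tilde g$. ∎

## 3. The merging level is superharmonic

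The following lemma involves no dynamics.

**Lemma 2.** *Let $U:H\times\mathbb D\to[0,\infty)$ be continuous, and pluriharmonic on $W=\{U>0\}\cap(H\times\operatorname{int}\mathbb D)$. Let $h$ be a positive harmonic function on $H$ with $U_s>h(s)$ on $\partial\mathbb D$.*

*Suppose that $\{U=0\}$ is the union of the graphs of two nonempty families $\mathcal A,\mathcal B$ of holomorphic maps $H\to\mathbb D$. Suppose also that, for every $s$, the sets*
$$A(s)=\{g(s):g\in\mathcal A\},\qquad B(s)=\{g(s):g\in\mathcal B\}$$
*are compact and disjoint. Put*
$$M(s)=\inf\Big\{\max_\Gamma U_s:\ \Gamma\text{ is a path in }\mathbb D\text{ from }A(s)\text{ to }B(s)\Big\}.$$
*Then $\rho=\min(M,h)$ is positive, continuous and superharmonic.*

*Proof.* **Positivity.** Choose disjoint open neighbourhoods of $A(s)$ and $B(s)$. Their union contains $\{U_s\le\epsilon\}$ for some $\epsilon>0$, so $M(s)\ge\epsilon$.

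**Continuity.** Over a closed disc in $H$, the function $U$ is uniformly continuous and $\mathcal A\cup\mathcal B$ is equicontinuous. Let $\epsilon>0$, and let $s,s'$ be sufficiently close points of this disc. Then $|U_s-U_{s'}|\le\epsilon$, and $U_{s'}\le\epsilon$ on every segment $[g(s),g(s')]$ with $g\in\mathcal A\cup\mathcal B$. Adding such segments to the ends of a path gives $M(s')\le M(s)+\epsilon$. The same holds with $s,s'$ exchanged.

**An exceptional set.** The function $\partial U/\partial z$ is holomorphic on $W$. Every component of a fibre of $W$ has a zero of $U_s$ on its boundary, so $U_s$ is nonconstant on it. Thus $Z=\{\partial U/\partial z=0\}\subset W$ is empty or is a complex curve with no vertical component. Outside a closed discrete subset $Z_0$ of $W$, it is locally a holomorphic graph $z=c(s)$.

The set $Y=\{(s,z):U(s,z)=\rho(s)\}$ lies in $W$ and projects properly to $H$. Hence the projection $\Sigma$ of $Y\cap Z_0$ is locally finite in $H$.

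We claim that near each $s_0\notin\Sigma$ there is a harmonic function $v\ge\rho$ with $v(s_0)=\rho(s_0)$. This gives the local super-mean inequality off $\Sigma$. The lemma then follows, because isolated points are removable for bounded superharmonic functions.

**Finding a critical point.** If $\rho(s_0)=h(s_0)$, take $v=h$. Otherwise put $t=M(s_0)<h(s_0)$.

Each component of $\{U_{s_0}<t\}$ is relatively compact in $\operatorname{int}\mathbb D$. By the minimum principle it contains a zero of $U_{s_0}$. By the definition of $M$, it cannot meet both $A(s_0)$ and $B(s_0)$. Accordingly, write $\{U_{s_0}<t\}=O_A\sqcup O_B$.

Since $U_{s_0}$ has no positive local minimum in $\operatorname{int}\mathbb D$,
$$\{U_{s_0}\le t\}=\overline{O_A}\cup\overline{O_B}.$$
If these two closures were disjoint, the argument for positivity would give $M(s_0)>t$. So they share a point $c_0$, and $U_{s_0}(c_0)=t$. Near a regular point of level $t$, the set $\{U_{s_0}<t\}$ is connected. Hence $c_0$ is critical, and $(s_0,c_0)\in Z\setminus Z_0$.

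**Following the critical point.** Near $(s_0,c_0)$ write $U=\operatorname{Re}\Phi$ with $\Phi$ holomorphic. Then $\partial\Phi/\partial z$ is a unit times $(z-c(s))^{k-1}$ for some $k\ge2$. Therefore $\Phi(s,z)-\Phi(s,c(s))=\xi^k$, where $(s,\xi)$ are local holomorphic coordinates. Thus
$$U=v(s)+\operatorname{Re}\xi^k,\qquad v(s)=U(s,c(s)).$$
The function $v$ is harmonic, and $v(s_0)=t$.

Choose points of $O_A$ and $O_B$ close to $c_0$, with coordinates $\xi_A$ and $\xi_B$. Both have $\operatorname{Re}\xi^k<0$. So in each nearby fibre, $U_s\le v(s)$ on the broken segment $[\xi_A,0]\cup[0,\xi_B]$.

Over $s_0$, the ends of this segment are joined to $A(s_0)$ and $B(s_0)$ by paths on which $U_{s_0}\le t-2\epsilon$, for some $\epsilon>0$. For $s$ near $s_0$, add short segments at the ends of these paths. This joins the ends of the broken segment over $s$ to $A(s)$ and $B(s)$, by paths on which $U_s\le t-\epsilon\le v(s)$. Hence $M(s)\le v(s)$, as claimed. ∎

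## 4. Loops of small linking number

In this section and the next, assume that $|\operatorname{Jac}f|\le1$ and that $J$ is connected.

On $D(s)$ use the rescaled coordinate $w=x_0e^{-s/d_0}$. As $\operatorname{Re}s\to\infty$,
$$a_0x_{-1}e^{-s}=(p_0(x_0)-x_1)e^{-s}\longrightarrow w^{d_0}-1,$$
locally uniformly in $w$ and uniformly in $\operatorname{Im}s$. So compact subsets of $\{w^{d_0}\ne1\}$ eventually lie in $V^-$. Put $\ell(s)=\operatorname{Re}s+d_0\beta_0$. On such compact sets, (1)–(3) give
$$a_0\varphi^-e^{-s}\to w^{d_0}-1,\qquad u-\ell(s)\to\log|w^{d_0}-1|. \tag{5}$$

Choose small disjoint closed round discs in the $w$-plane, centered at the $d_0$-th roots of unity, on which $|w^{d_0}-1|\le\frac12$. Let $\Delta_1(s),\dots,\Delta_{d_0}(s)$ be the corresponding discs in $D(s)$. Fix $R_1$ larger than the moduli of all roots of $p_0$.

By (5) and the maximum principle, there are $\sigma_1>\sigma$ and $C$ such that the following hold for $\operatorname{Re}s\ge\sigma_1$.

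- **(a)** We have $\operatorname{lk}(\partial\Delta_j)=1$. Moreover $u\ge\ell-C>0$ on $\partial\Delta_j$, and $u\le\ell-\frac12$ on $\Delta_j$.
- **(b)** The disc $\{|w|\le2\}$ lies in $\operatorname{int}D(s)$. The zeros of $u$ in it lie in $\bigcup_j\Delta_j$, and $u\ge\ell+1$ on its boundary.
- **(c)** The disc $\{|x_0|\le R_1\}$ lies in $\{|w|<2\}\cap V^-$, and $|u-\ell|<\frac14$ on it.

By (a), each $\Delta_j(s)$ meets $K^-$.

**Proposition 3.** *Let $\operatorname{Re}s\ge\sigma_1$ and $i\ne j$. Every path $\Gamma\subset D(s)$ from $K^-\cap\Delta_j(s)$ to $K^-\cap\Delta_i(s)$ satisfies $\max_\Gamma u\ge\operatorname{Re}s$.*

*Proof.* Fix $k\ge1$. For $S$ in the half-plane $H_k=\{\operatorname{Re}S\ge d^k\sigma_1\}$, consider the Jordan curve
$$\gamma(S)=f^k\big(\partial\Delta_j(d^{-k}S)\big)\subset D(S).$$
It depends continuously on $S$, avoids $K^-$, and has linking number $d^{-k}$. By (a), there is a constant $C'\ge0$ such that
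$$u\ge d^{-2k}\operatorname{Re}S-C'\quad\text{on }\gamma(S). \tag{6}$$

For $g\in\mathcal G$, the winding number of $\gamma(S)$ about $g(S)$, in the coordinate $z$, is independent of $S\in H_k$. Let $\mathcal A$ consist of those $g$ for which it is 1, and $\mathcal B$ of those for which it is 0.

These are complementary closed subsets of the compact family $\mathcal G$. So $A(S)$ and $B(S)$ are disjoint compact sets for every $S\in H$. Both are nonempty, because $f^k(\Delta_j)$ and $f^k(\Delta_i)$ are disjoint discs that meet $K^-$.

By (4), Lemma 2 applies with $h(S)=d^{-2k}\operatorname{Re}S$. It gives a positive superharmonic function $\rho=\min(M,h)$ on all of $H$. For $S\in H_k$, every path from $A(S)$ to $B(S)$ crosses $\gamma(S)$. So (6) gives
$$\rho(S)\ge d^{-2k}\operatorname{Re}S-C'\qquad(S\in H_k).$$

For large $X$, the function
$$\rho(S)-(d^{-2k}X-C')\frac{\operatorname{Re}S-\sigma}{X-\sigma}$$
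is superharmonic and bounded below on the strip $\sigma<\operatorname{Re}S<X$. Its lower limits on both boundary lines are nonnegative. By the Phragmén–Lindelöf principle, it is nonnegative. Letting $X\to\infty$ gives
$$M(S)\ge\rho(S)\ge d^{-2k}(\operatorname{Re}S-\sigma).$$

Now take $S=d^ks$. The path $f^k(\Gamma)$ joins $A(S)$ to $B(S)$, and $u\circ f^k=d^{-k}u$. Therefore
$$\max_\Gamma u\ge\operatorname{Re}s-\sigma d^{-k}.$$
Neither $\sigma$ nor $\sigma_1$ depends on $k$, so we may let $k\to\infty$. ∎

**Proposition 4.** *Let $\operatorname{Re}s\ge\sigma_1$. Every critical point $c$ of $u|_{D(s)}$ with $|x_0|<R_1$ satisfies $u(c)\ge\operatorname{Re}s$.*

*Proof.* Suppose not. Choose a regular value $t$ of $u|_{D(s)}$ with $u(c)<t<\min(\operatorname{Re}s,\ell+1)$. Let $\Omega$ be the component of $\{u<t\}\cap D(s)$ containing $c$. By (b), it is relatively compact in $\{|w|<2\}$. By the maximum principle it is a Jordan domain, and by the minimum principle it meets $K^-$.

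By (a) and (c), all the discs $\Delta_i$ lie in $\{u<t\}$. So (b) and Proposition 3 show that $\Omega$ contains exactly one of them, say $\Delta_j$, and misses the others.

The function $u$ is harmonic near the closure of the annulus $\Omega\setminus\Delta_j$, and $\operatorname{lk}(\partial\Delta_j)=1$. Hence $u=\log|\psi|$ there, where $\psi$ is a single-valued holomorphic function with winding number 1 along $\partial\Omega$.

We have $|\psi|>|\psi(c)|$ on $\partial\Omega$, and $|\psi|<|\psi(c)|$ on $\partial\Delta_j$. By the argument principle, $\psi-\psi(c)$ has exactly one zero in the annulus, counted with multiplicity. But $c$ is a multiple zero, a contradiction. ∎

## 5. The equality case

Where $x_0$ is bounded and $x_1$ is large, both Böttcher functions are defined. Put
$$F=\varphi^++a_0\varphi^-,\qquad t=x_0,\qquad \varepsilon=1/x_1 .$$
By (3), $F=p_0(t)+O(\varepsilon)$. So $F$ extends holomorphically across $\varepsilon=0$. Also $1/\varphi^+=\varepsilon(1+O(\varepsilon^2))$, so $(t,1/\varphi^+)$ is another coordinate system along $\varepsilon=0$.

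**Proposition 5.** *We have $\beta_0\ge0$. If $\beta_0=0$, then $p_0(t)=t^{d_0}$, and near $(t,\varepsilon)=(0,0)$*
$$F=E(t,\varepsilon)\,\big(t-c(\varepsilon)\big)^{d_0}, \tag{7}$$
*where $E$ and $c$ are holomorphic, $E(0,0)\neq0$ and $c(0)=0$.*

*Proof.* For large $\zeta$, let $F_\zeta$ be the restriction of $F$ to the disc $\{\varphi^+=\zeta,\ |t|<R_1\}$. It converges to $p_0$ as $\zeta\to\infty$. So it has $d_0$ zeros and $d_0-1$ critical points, counted with multiplicity. Its critical values $v_1(\zeta),\dots,v_{d_0-1}(\zeta)$ are bounded, and their symmetric polynomials are holomorphic near $\zeta=\infty$.

By (1) and (2), on this disc
$$u=\log|\zeta|+d_0\beta_0+\log|1-F_\zeta/\zeta| .$$
Critical points of $F_\zeta$ are therefore critical points of $u$ on the disc. Proposition 4 gives
$$|1-v_i(\zeta)/\zeta|\ge e^{-d_0\beta_0}$$
for all $i$ and all large $\zeta$. Letting $\zeta\to\infty$ gives $\beta_0\ge0$.

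Suppose that $\beta_0=0$. The holomorphic function $\prod_i(1-v_i/\zeta)$ has modulus at least 1 and equals 1 at infinity, so it is constant. Thus every factor has modulus 1, which means that
$$2\operatorname{Re}(v_i/\zeta)=|v_i/\zeta|^2 .$$
The holomorphic function $\sum_i v_i/\zeta$ now has nonnegative real part and vanishes at infinity. It is therefore zero, and so every $v_i$ is zero.

Thus all $d_0-1$ critical points of $F_\zeta$ are zeros of $F_\zeta$. The number of distinct zeros is then $d_0-(d_0-1)=1$. This zero is the mean of the zeros, so it depends holomorphically on $1/\zeta$, including at $1/\zeta=0$.

In the limit $p_0$ has a single root, which is 0 because $p_0$ is centered. The divisor of $F$ is $d_0$ times a smooth curve through the origin, transverse to $\varepsilon=0$. This is (7). ∎

## 6. Equality is impossible

Suppose that $f$ is conservative and $J$ is connected. Proposition 5 gives $\beta_n\ge0$ for all $n$. By (1), all $\beta_n$ vanish and all $|a_n|=1$. So the second part of Proposition 5 applies at every index. **Theorem A therefore follows from the next proposition.**

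**Proposition 6.** *If $|a_n|=1$ and $p_n(x)=x^{d_n}$ for all $n$, then (7) fails at some index.*

*Proof.* Assume that (7) holds at every index.

**Step 1. Expansions.** Choose numbers $\lambda_n$ of modulus 1 with $\lambda_{n+1}=a_n\lambda_{n-1}$, and replace $x_n$ by $x_n/\lambda_n$. The recurrence becomes
$$x_{n+1}+x_{n-1}=b_nx_n^{d_n},\qquad b_n=\lambda_n^{d_n}/\lambda_{n+1},\qquad |b_n|=1 .$$
The sequence $b_n$ need not be periodic. After division by a constant, $F=\Phi^++\Phi^-$, where
$$\Phi^+=x_1\prod_{n\ge1}\Big(1-\frac{x_{n-1}}{b_nx_n^{d_n}}\Big)^{1/(d_1\cdots d_n)} \tag{8}$$
and $\Phi^-$ is obtained by negating all indices. Property (7) is unchanged, and now $F(t,0)=b_0t^{d_0}$.

Below, $O(\varepsilon^k)$ denotes a holomorphic germ in $(t,\varepsilon)$ divisible by $\varepsilon^k$. The factors with $n\ge3$ in (8) are $1+O(\varepsilon^{d_1d_2})$. Also $x_{-1}=-1/\varepsilon+b_0t^{d_0}$. Expanding the second factor of each of $\Phi^\pm$ gives, modulo $t^{d_0}$,
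$$F\equiv Q-\kappa_+\varepsilon^{N_+}(1+O(\varepsilon))-\kappa_-\varepsilon^{N_-}(1+O(\varepsilon)). \tag{9}$$
Here
$$Q=\frac1\varepsilon\Big(1-\frac{t\varepsilon^{d_1}}{b_1}\Big)^{1/d_1}-\frac1\varepsilon\Big(1-\frac{t(-\varepsilon)^{d_{-1}}}{b_{-1}}\Big)^{1/d_{-1}},$$
$$N_\pm=d_{\pm1}d_{\pm2}-2,\qquad \kappa_\pm=\frac{(\pm1)^{N_\pm}}{d_{\pm1}d_{\pm2}\,b_{\pm2}\,b_{\pm1}^{d_{\pm2}}}.$$

Write $F=\sum_jF_j(\varepsilon)t^j$. By (7),
$$F_j=\binom{d_0}{j}b_0\,(-c)^{d_0-j}(1+O(\varepsilon))\qquad(0\le j<d_0). \tag{10}$$
Since $c(0)=0$, the orders of vanishing in $\varepsilon$ satisfy
$$\operatorname{ord}F_{j+1}<\operatorname{ord}F_j\quad\text{whenever }F_j\not\equiv0\text{ and }j+1<d_0. \tag{11}$$

**Step 2. Leading terms.** Put $r_n=(-1)^{d_{n+1}}b_{n+1}/b_{n-1}$, so that $|r_n|=1$. There are two cases.

*Case I: $d_1=d_{-1}$ and $r_0=1$.* Then $Q=0$. If the two remaining leading terms in (9) did not cancel, we would have $\operatorname{ord}F_0<\operatorname{ord}F_1$, contrary to (11). So $N_+=N_-$ and $\kappa_+=-\kappa_-$. That is, $d_2=d_{-2}$ and $b_2=-b_{-2}$.

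*Case II: otherwise.* Put $e=\min(d_1,d_{-1})$. The coefficient of $t$ in $Q$ is
$$-\frac{\varepsilon^{d_1-1}}{d_1b_1}+\frac{(-1)^{d_{-1}}\varepsilon^{d_{-1}-1}}{d_{-1}b_{-1}},$$
which has order exactly $e-1$. Since $N_\pm\ge2e-2>e-1$, we get $\operatorname{ord}F_1=e-1$.

If $d_0\ge3$, then (9) gives $\operatorname{ord}F_2\ge2e-2$, contrary to (11). So $d_0=2$, and (10) gives
$$F_1^2=4b_0F_0\,(1+O(\varepsilon)). \tag{12}$$
Suppose that $d_1\ne d_{-1}$. The coefficient of $\varepsilon^{2e-2}$ in (12) then has modulus $1/e^2$ on the left, and modulus $0$ or $2/e$ on the right. This is impossible.

So $d_1=d_{-1}$ in both cases. Applying this at every index gives $d_{n+2}=d_n$ for all $n$. In Case II we thus have $d_{\pm2}=2$, and the leading terms of (12) give
$$(1-r_0)^2=-2d_1\big(r_1^{-1}+r_0^2\,r_{-1}\big).$$
This equation also holds in Case I, where $r_0=1$ and $r_1r_{-1}=b_2/b_{-2}=-1$.

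Divide by $-r_0$ and put $\omega_n=r_nr_{n+1}$. At every index we obtain
$$|1-r_n|^2=2d_{n+1}(\overline{\omega_n}+\omega_{n-1}),\qquad\text{and }d_n=2\text{ if }r_n\ne1. \tag{13}$$

**Step 3. Solving (13).** If $r_n\ne1$, the unit numbers $\overline{\omega_n}$ and $\omega_{n-1}$ have a positive real sum. Then $\omega_{n-1}=\omega_n$, and this number has positive real part.

It follows that $\operatorname{Re}\omega_n>0$ for every $n$. Indeed, either one of $r_n,r_{n+1}$ differs from 1, or $\omega_n=1$. So the right side of (13) never vanishes. Therefore all $r_n\ne1$, all $d_n=2$, and $\omega_n=\omega$ is constant, with
$$|1-r_n|^2=8\operatorname{Re}\omega .$$

Hence $r_{n+1}\in\{r_n,\overline{r_n}\}$. The second choice gives $\omega=1$ and $|1-r_n|^2=8$, which is impossible. So $r_n=r$ is constant. With $\tau=r+r^{-1}$, equation (13) reads
$$4\tau^2+\tau-10=0. \tag{14}$$
The discriminant is 161, so $\tau$ is irrational.

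**Step 4. The remaining case.** Choose $q$ with $q^2=r$. We may multiply all even $\lambda_n$ by one unit number $\alpha$, and all odd $\lambda_n$ by another, $\alpha'$. This multiplies $(b_0,b_1)$ by $(\alpha^2/\alpha',\alpha'^2/\alpha)$ and preserves $r$. So we may assume that $b_0=1$ and $b_1=q$. Then $b_n=q^n$ for all $n$.

Write $O_k$ for terms of total degree at least $k$ in $(t,\varepsilon)$. Formula (8) gives
$$\varepsilon\Phi^+=(1-q^{-1}t\varepsilon^2)^{1/2}\Big(1-\frac{q^{-4}\varepsilon^3}{(1-q^{-1}t\varepsilon^2)^2}\Big)^{1/4}(1-q^{-10}\varepsilon^6)^{1/8}+O_9 .$$
Hence
$$\Phi^+=\frac1\varepsilon-\frac{t\varepsilon}{2q}-\frac{\varepsilon^2}{4q^4}-\frac{t^2\varepsilon^3}{8q^2}-\frac{3t\varepsilon^4}{8q^5}-\Big(\frac3{32q^8}+\frac1{8q^{10}}\Big)\varepsilon^5+O_8 .$$
To obtain $\Phi^-$, replace $q$ by $q^{-1}$ and the first term by $x_{-1}=-1/\varepsilon+t^2$. In the other terms, replace $\varepsilon$ by $1/x_{-1}=-\varepsilon-t^2\varepsilon^2+O_7$.

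Put $\delta=q-q^{-1}$ and $\theta=q^2-q^{-2}$. Adding the two expansions gives $F=F^{(2)}+F^{(5)}+O_8$, where
$$F^{(2)}=t^2+\frac\delta2t\varepsilon-\frac{q^4+q^{-4}}4\varepsilon^2,$$
$$F^{(5)}=\frac q2t^3\varepsilon^2+\Big(\frac\theta8-\frac{q^4}2\Big)t^2\varepsilon^3-\frac38(q^5+q^{-5})t\varepsilon^4+\Big(\frac{3(q^8-q^{-8})}{32}+\frac{q^{10}-q^{-10}}8\Big)\varepsilon^5 .$$
Since $\delta^2=\tau-2$, equation (14) says that $F^{(2)}=L^2$, where $L=t+\delta\varepsilon/4$.

By (7), $F$ is the square of a holomorphic germ. Write this germ as $L+X_2+X_3+\cdots$, with $X_j$ homogeneous of degree $j$. As $F$ has no terms of degree 3 or 4, we get $X_2=X_3=0$ and $F^{(5)}=2LX_4$. So $F^{(5)}$ must vanish at $(t,\varepsilon)=(-\delta/4,1)$.

We evaluate it there. By (14), $q\delta/8+q^4/2=\theta(1+4\tau)/16$. So the first two terms of $F^{(5)}$ contribute $\theta(\tau-2)(1-4\tau)/256$. For the other terms, use
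$$\delta(q^5+q^{-5})=\theta(\tau^2-\tau-1),\quad q^8-q^{-8}=\theta(\tau^3-2\tau),\quad q^{10}-q^{-10}=\theta(\tau^4-3\tau^2+1).$$
The result is
$$\begin{aligned}256\,F^{(5)}(-\delta/4,1)&=\theta\,(32\tau^4+24\tau^3-76\tau^2-63\tau+6)\\&=\theta\,\big[(8\tau^2+4\tau)(4\tau^2+\tau-10)+6-23\tau\big]\\&=\theta\,(6-23\tau).\end{aligned}$$
This is nonzero, because $\theta^2=\tau^2-4$ and $\tau$ is irrational. This contradiction proves Proposition 6, and with it Theorem A. ∎

## 7. Consequences and sharpness

### Proof of Theorem B

**Part 1.** Put $\Lambda=-\log|\operatorname{Jac}f|$. By Proposition 5 all $\beta_n\ge0$. By (1), $(d_n-1)\beta_n\le\Lambda$, so $\beta_n\le\Lambda$ and $d_n\beta_n\le2\Lambda$. Hence $\log|a_n|=\beta_{n-1}-d_n\beta_n$ lies in $[-2\Lambda,\Lambda]$.

**Part 2.** By part 1 and (F3), it is enough to bound the roots of the $p_n$. Put $A=1+\max_n|a_n|$. Let $N$ be the largest modulus of a root of any $p_n$; after shifting indices, it is attained by $p_0$. We show that $K$ is disconnected if $N>8d_0^2A$.

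For $\lambda\in[0,1]$, consider a bounded solution of
$$p_n(x_n)=\lambda(x_{n+1}+a_nx_{n-1}),\qquad n\in\mathbb Z, \tag{15}$$
and put $X=\sup|x_n|$. If $X>2N$, then (15) gives $X^2/4\le AX$, so $X\le4A<2N$, a contradiction. Thus $X\le2N$, and $x_0$ belongs to $P=\{|p_0|\le2AN\}$. In particular $x_0(K)\subset P$.

Every point of $P$ lies within $(2AN)^{1/2}$ of a root of $p_0$. Since $p_0$ is centered, two of its roots are at least $N$ apart. As $N>2d_0(2AN)^{1/2}$, the set $P$ is disconnected. Each of its components $P'$ contains a root.

For $m$-periodic sequences, (15) is a holomorphic system of $m$ equations in $m$ unknowns. Consider it on the open set where all $|x_n|<3N$ and $x_0$ lies in a small neighbourhood of $P'$. The bounds above exclude solutions on the boundary, so the Brouwer degree is independent of $\lambda$. It is positive at $\lambda=0$. Hence $f$ has a fixed point with $x_0\in P'$.

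So $x_0(K)$ meets every component of $P$. Thus $K$ is disconnected, and by (F3) so is $J$.

**Part 3.** There are finitely many multidegrees with product $d$. For each, take the compact set of part 2 with $\delta=1/2$. By Theorem A, $|\operatorname{Jac}f|<1$ on these sets, so $|\operatorname{Jac}f|\le\theta_d$ on them for some $\theta_d\in[1/2,1)$. For $|\operatorname{Jac}f|>1$, apply this to $f^{-1}$, which has the same Julia set and dynamical degree. ∎

### Proof of Corollary C

We have $\chi^+\ge\log d$ [BS3] and $\chi^++\chi^-=\log|\operatorname{Jac}f|$. Part 1 follows from Theorem A and (F2).

For part 2 we may assume that $|\operatorname{Jac}f|\le1$. Then $|\chi^-|=\chi^+-\log|\operatorname{Jac}f|>\log d$, using part 1 in the conservative case. Young's dimension formula, in the form valid for these maps (see [BS3] and [D2, §3]), gives
$$\dim\mu_f=\log d\,\Big(\frac1{\chi^+}+\frac1{|\chi^-|}\Big)<2 .$$

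Dujardin proves the conclusion of part 3 when one of the maps is not conservative [D2, Thm. 2.1]. He also proves it when both are conservative and one has a disconnected Julia set [D2, Thm. 3.1]. By Theorem A these cases are exhaustive. ∎

### Sharpness

The following elementary example shows that necessarily $\theta_d\to1$ as $d\to\infty$. Together with inverses, it realizes every Jacobian of modulus different from 1.

**Proposition 7.** *Let $0<|a|<1$. For all large $d$, the map $f(x,y)=(y,y^d-ax)$ has a connected Julia set.*

*Proof.* Put $R=3^{1/(d-1)}$ and $r=(3/d)^{1/(d-1)}$. Both tend to 1, while $r^d\to0$. So $r^d+|a|R<r$ for large $d$.

We check the criterion (F2). Let $(x_n)$ be the orbit of a point of $W^u(p)\cap U^+$. It is bounded as $n\to-\infty$ and escapes as $n\to+\infty$.

If $|x_{n-1}|>\max(|x_n|,R)$ for some $n$, then $|x_{n-2}|\ge2|x_{n-1}|$, and by induction the backward orbit escapes. So $|x_{n-1}|\le\max(|x_n|,R)$ for all $n$. Consequently $|x_n|\le r$ would imply $|x_{n+1}|<r$, and the forward orbit would be bounded. Thus $d|x_n|^{d-1}\ge3$ for all $n$.

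Let $v\ne0$ be tangent to $W^u(p)$ at our point, and let $v_n$ be the derivative of $x_n$ along $v$. Then
$$v_{n+1}+av_{n-1}=d\,x_n^{d-1}v_n,$$
and $v_n\to0$ as $n\to-\infty$. If $|v_{n-1}|\ge|v_n|$ for some $n$, then $|v_{n-2}|\ge2|v_{n-1}|>0$, and induction contradicts this limit. So $|v_{n-1}|<|v_n|$ for all $n$.

For large $n$ it follows that
$$\frac{v_{n+1}}{x_{n+1}}=d\,\frac{v_n}{x_n}\big(1+O(1/|x_n|)\big).$$
The errors are summable, so $2\,\partial G^+(v)=\lim d^{-n}v_{n+1}/x_{n+1}\neq0$. By (F2), $J$ is connected. ∎
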